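\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}

\newcommand\R{\mathbb{R}}
\newcommand\Sp{\mathbb{S}}
\newcommand\HH{\mathcal{H}}
\newcommand\EE{\mathcal{E}}
\newcommand\KK{\mathcal{K}}
\newcommand\Sh{\mathcal{S}}
\newcommand\RR{\mathcal{R}}
\newcommand\one{\mathbf{1}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\jb[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-Critical Wave Equation]{Weak Soliton Resolution In Continuous Time For The Three-Dimensional Energy-Critical Wave Equation Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of the focusing quintic wave equation on $\R^3$ that stay bounded in the energy space. They may be global or blow up in finite time, and no symmetry or smallness is assumed. We prove that such a solution is the sum of a free wave, a bounded number of dilated and translated elements of a fixed compact set, and a remainder that tends to zero in the energy norm through all times. In this generality, a decomposition with a strongly vanishing remainder was known only along a sequence of times. As in the work of Tao and of Roy on Schr\"odinger equations in dimensions five and higher, we pair the past and the future Duhamel integrals of the nonradiative term. For three-dimensional waves, dispersion is far too weak to control this pairing, and two further ingredients are needed. The first is a flux estimate on arbitrary light cones, valid in spite of the focusing sign. The second is a modification of the fundamental solution near the few points where a light cone meets the region in which the solution is strongly nonlinear.
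\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the real-valued solutions of the focusing energy-critical wave equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=u^5,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
We write $\vec u:=(u,\partial_tu)$ and $\HH:=\dot H^1\times L^2$. The free evolution is a unitary group $\vec S(t)$ on $\HH$, and $S(t)f$ denotes the first component of $\vec S(t)f$. We recall the local theory (see e.g. \cite{KM}).

\begin{thm}
For every initial datum in $\HH$ there is a unique maximal solution $\vec u\in C([0,T_+);\HH)$, with $0<T_+\le\infty$. It depends continuously on the datum. Here a solution is required to lie in $L^5_tL^{10}_x$ on compact time intervals and to satisfy
\begin{equation}\label{Duh}
\vec S(-b)\vec u(b)-\vec S(-a)\vec u(a)=D([a,b]):=\int_a^b\vec S(-s)\big(0,u^5(s)\big)\,ds .
\end{equation}
\end{thm}

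We study the solutions such that, for some $A<\infty$,
\begin{equation}\label{Bound}
\sup_{0\le t<T_+}\|\vec u(t)\|_{\HH}\le A .
\end{equation}
They need not scatter. The equation has the stationary solution $(1+|x|^2/3)^{-1/2}$, infinitely many sign-changing ones \cite{Ding}, and their Lorentz transforms; these are the solitons. There are also bounded solutions in which a soliton concentrates in finite time \cite{KST}, or changes its scale indefinitely \cite{DK}. The \textit{soliton resolution conjecture} predicts that, as $t\to T_+$, every solution obeying \eqref{Bound} becomes a free wave plus finitely many dilated and translated solitons.

For radial data the conjecture was proved in \cite{DKMrad}; see \cite{JL} and the references there for higher dimensions. Without symmetry, the free wave was constructed in \cite{DKMscat}. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} then obtained the resolution along one sequence $t_n\to T_+$, selected by means of a Morawetz estimate. To our knowledge, all nonradial decompositions valid through all times restrict the number or the nature of the solitons. See \cite{DKMsmall} for solutions of size close to that of the ground state, \cite{CHS5} for one nondegenerate core in dimension five, and the introduction of \cite{CHS3} for other recent results. Moreover Chen, Holmer and Shen \cite{CHS3,CHS5} have given nonradial counterexamples, in dimensions three and five, to the version of the conjecture in which the profiles are fixed once and for all.

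A formulation that lets the profiles vary in a compact set was introduced by Tao \cite{Tao}. He proved it for energy-subcritical Schr\"odinger equations in dimensions $n\ge5$, and Roy \cite{Roy} proved it for their fourth-order analogues in the same dimensions. Since \eqref{NLW} is critical, we have to add the dilations to the translations used there. Let $G$ be the group of unitary maps
\[
T_{x_0,\lambda}(f_0,f_1):=\Big(\lambda^{-\frac12}f_0\Big(\frac{\cdot-x_0}{\lambda}\Big),\ \lambda^{-\frac32}f_1\Big(\frac{\cdot-x_0}{\lambda}\Big)\Big),\qquad x_0\in\R^3,\ \lambda>0 .
\]

\begin{defin}{\textbf{``$G$-precompactness with $J$ components''}, after \cite{Tao}.}
For $K\subset\HH$ let
\[
J(GK):=\{T_1f_1+\dots+T_Jf_J:\ T_j\in G,\ f_j\in K\}.
\]
A subset of $\HH$ is $G$-precompact with $J$ components if it lies in $J(GK)$ for some compact $K$.
\end{defin}

Our result is the following.

\begin{thm}{\textbf{``Weak soliton resolution in continuous time''}}\label{Main}
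Let $u$ be a solution of \eqref{NLW} satisfying \eqref{Bound}, with $T_+$ finite or infinite. There exist $u_+\in\HH$, a compact set $K\subset\HH$, and an integer $J$ depending only on $A$, such that
\[
\vec u(t)=\vec S(t)u_++\vec v(t),\qquad \lim_{t\to T_+}\dist_{\HH}\big(\vec v(t),J(GK)\big)=0 .
\]
We call $\vec S(t)u_+$ the radiative part and $\vec v$ the nonradiative part of the solution.
\end{thm}

\begin{rem}
Two comments are in order.
\begin{itemize}
\item It follows that \emph{every} sequence $t_n\to T_+$ has a subsequence along which
\[
\vec u(t_n)=\vec S(t_n)u_++\sum_{j=1}^{J'}T_n^jU^j+o_{\HH}(1),
\]
where $J'\le J$, $U^j\in\HH$, and $(T_n^j)^{-1}T_n^k$ leaves every compact subset of $G$ if $j\ne k$. To see this, extract limits in $K$ and merge the terms for which $(T_n^j)^{-1}T_n^k$ converges. Thus the profile decomposition \cite{BG} of $\vec v(t_n)$ is finite, it involves no time translation, and its remainder vanishes in energy, not only in Strichartz norms.
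\item We do not prove that the $U^j$ are solitons, so the full conjecture remains open. In \cite{DJKM} the profiles are identified along one sequence of times. Theorem \ref{Main} shows that at all other times, including during possible collisions, no energy of $\vec v$ is dispersed in space or spread over many scales. Its proof does not use \cite{DJKM} or \cite{DKMscat}.
\end{itemize}
\end{rem}

\section{Basic estimates}

Here we collect the linear tools. Let $P_N$ ($N\in2^{\mathbb Z}$), $P_{\le N}$ and $P_{>N}$ be the usual smooth radial Littlewood--Paley projections. Let $\tilde P_1$ have a real radial symbol in $C_c^\infty(\R^3\setminus\{0\})$ and satisfy $\tilde P_1P_1=P_1$. The first statement is the standard computation in polar coordinates.

\begin{prop}{\textbf{``Dispersive estimates''}}\label{Disp}
The convolution kernels of $\cos(t|\nabla|)\tilde P_1$ and $|\nabla|^{-1}\sin(t|\nabla|)\tilde P_1$ are $O(\jb{t}^{-1}\jb{|x|-|t|}^{-3})$. The first one equals
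\begin{equation}\label{Kernel}
\KK(t,x)=\frac{g(|x|-t)+g(|x|+t)}{|x|},\qquad\text{where }\hat g\in C_c^\infty(\R\setminus\{0\}).
\end{equation}
\end{prop}

\begin{prop}{\textbf{``Strichartz estimates''} \cite{GV}}
We have
\begin{gather}
\|\vec w\|_{L^\infty_t\HH}+\|w\|_{L^4_tL^{12}_x\cap L^5_tL^{10}_x\cap L^8_{t,x}}\lesssim\|\vec w(0)\|_\HH+\|(\partial_t^2-\Delta)w\|_{L^1_tL^2_x},\label{Str}\\
\|P_NS(t)f\|_{L^4_{t,x}}\lesssim N^{-\frac12}\|P_Nf\|_\HH .\label{Str4}
\end{gather}
\end{prop}

Let $\Sp_r$ be a sphere of radius $r$ and $\nabla_\perp$ the tangential gradient. The trace inequality and the two-dimensional Gagliardo--Nirenberg inequality give, uniformly in $r$ and for $p\in\{6,8\}$,
\begin{gather}
\int_{\Sp_r}\varphi^2\le2\|\varphi\|_{L^2(\R^3)}\|\nabla\varphi\|_{L^2(\R^3)},\label{Trace}\\
\int_{\Sp_r}|\varphi|^p\lesssim\int_{\Sp_r}\varphi^4\ \Big(\int_{\Sp_r}|\nabla_\perp\varphi|^2+r^{-2}\varphi^2\Big)^{\frac{p-4}2}.\label{GN}
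\end{gather}

\begin{prop}{\textbf{``Refined estimates''}}
For $N_0\in2^{\mathbb Z}$ let $a[\varphi]:=\sup_{N>N_0}N^{-1/2}|P_N\varphi|$. Then, for measurable $E\subset\R\times\R^3$,
\begin{gather}
\int_{\Sp_r}|P_{>N_0}\varphi|^4\lesssim\sup_{\Sp_r}a[\varphi]^2\ \|\nabla\varphi\|_{L^2}^2,\qquad\|\varphi\|_{L^4(\Sp_r)}\lesssim\|\nabla\varphi\|_{L^2},\label{Ref4}\\
\|P_{>N_0}S(t)f\|^2_{L^8(E)}\lesssim\sup_Ea[S(t)f]\ \|f\|_\HH .\label{Ref8}
\end{gather}
\end{prop}

\begin{proof}
We argue as in \cite{Hed}. Put $b:=\sup_NN^{1/2}|P_N\varphi|$. Then
\[
|P_{>N_0}\varphi|\le\sum_N\min\big(a[\varphi]N^{1/2},bN^{-1/2}\big)\lesssim(a[\varphi]\,b)^{1/2}.
\]
Now use $b^2\le\sum N|P_N\varphi|^2$ with \eqref{Trace}, or $b^4\le\sum N^2|P_N\varphi|^4$ with \eqref{Str4}. The second bound in \eqref{Ref4} follows from Bernstein's inequality as $N_0\to0$.
\end{proof}

\begin{prop}{\textbf{``Translation representation''} \cite[Chapter IV]{LP}}\label{Rep}
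There is a unitary map $\RR:\HH\to L^2(\R_\sigma\times\Sp^2)$, compatible with dilations, which conjugates $\vec S(t)$ to the translation by $t$ in $\sigma$ and has the following properties.
\begin{itemize}
\item If $f$ is supported in $|x|\le b$, then $\RR f$ is supported in $|\sigma|\le b$.
\item If $\RR f$ is supported in $\pm\sigma\ge a>0$, then $\vec S(t)f$ vanishes on $|x|<a+|t|$ for $\pm t\ge0$.
\end{itemize}
\end{prop}

\section{Notation}

From now on all solutions obey $\|\vec u(t)\|_\HH\le A$ on their time interval. Implicit constants may depend on $A$, unless they are called absolute. We write $\jb{\cdot,\cdot}$ for the scalar product of $\HH$.

If $E\subset\R\times\R^3$, then $\|w\|_{X(E)}:=\|\one_Ew\|_{L^5_tL^{10}_x}+\|\one_Ew\|_{L^8_{t,x}}$. The domain of dependence of an open set $\mathcal O\subset\R^3$ is
\[
\Gamma(\mathcal O):=\{(s,x):\overline B(x,|s|)\subset\mathcal O\}.
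\]
To $f\in\HH$ we attach the measure $\EE[f]:=(|\nabla f_0|^2+f_1^2+f_0^6)\,dx$. If $\chi$ is smooth and $|\chi|\le1$, H\"older's inequality gives
\begin{equation}\label{Cut}
\|\chi f\|_\HH\le\EE[f](\supp\chi)^{\frac12}+\|\nabla\chi\|_{L^3}\,\EE[f](\supp\nabla\chi)^{\frac16}.
\end{equation}

The letters $y=(t,x)$ and $z=(t_z,x_z)$ denote points of spacetime. We set
\[
\sigma_z(y):=|x-x_z|-|t-t_z|=\sigma_y(z).
\]
For a solution on a compact interval $I$, and any $z\in\R\times\R^3$, we define the shells
\[
\Sh_z(\ell,L):=\{y\in I\times\R^3:\ |\sigma_z(y)|\le\ell,\ L\le|t-t_z|\le2L\}.
\]
On a shell, $r$, $\partial_r$ and $\nabla_\perp$ refer to polar coordinates centered at $x_z$. Finally
\[
F:=P_1(u^5),\qquad dm:=\one_I(t)\,|F|\,dx\,dt .
\]

\section{Organization of the paper and novelties}

The scheme is that of \cite{Tao,Roy}. Section \ref{SecLoc} contains estimates localized to domains of dependence and to shells. In Section \ref{SecCon} we obtain $u_+$ as a weak limit, and we represent $\vec v$ both by an integral over the past and by an integral over the future. In Section \ref{SecFreq} we pair the two representations and deduce that $\vec v$ cannot follow a free wave for many periods. This rules out high frequencies away from the points where energy concentrates. In Section \ref{SecSpat} we show that long annuli around these points carry no energy, and we prove Theorem \ref{Main}. The estimate for the pairing is proved in Sections \ref{SecPert}--\ref{SecMod}.

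The device of pairing two Duhamel integrals appears in \cite{CKSTT}. For three-dimensional waves it was applied in \cite{KV,DLMM} to solutions already known to have a precompact orbit. Here, as in \cite{Tao,Roy}, compactness is the conclusion. Take frequency one, and two time intervals whose lengths and distance are about $L$. The kernel has size $L^{-1}$, so the direct bound for the pairing is $O(L)$, while we need $O(L^{-\delta})$. We close this gap in two steps.
\begin{itemize}
\item The kernel lives near a light cone, and we show that $m$ gives mass $O(\log L)$ to a shell of unit width. The energy flux through the shell has no sign. However, the derivative of $u$ along the null generators is controlled by a separate identity, and every concentration of $u$ on the shell consumes a definite amount of it. The bound for the pairing becomes $O(\log L)$.
\item What is left is the exchange of a narrow beam between two distant bubbles. We show that a shell meets the strongly nonlinear region in boundedly many small sets. Near each of them we replace the fundamental solution by a wave packet. These packets are then tested against the future Duhamel integral, which has bounded energy. This gains a power of $L$.
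\end{itemize}
The treatment of annuli is a variant of the channel of energy method \cite{DKMrad}. The final gluing is modelled on the bubble tree constructions of geometric analysis.

\section{Local estimates}\label{SecLoc}

We begin with the small data theory on a domain of dependence.

\begin{lem}\label{Small}
There is an absolute $\eta_0>0$ with the following property. Let $u$ be a solution on an interval $I\ni0$, and let $\Gamma:=\Gamma(\mathcal O)\cap(I\times\R^3)$. If $f=\vec u(0)$ on $\mathcal O$ and $\|S(t)f\|_{X(\Gamma)}\le\eta\le\eta_0$, then $\|u\|_{X(\Gamma)}\le2\eta$.
\end{lem}

\begin{proof}
By finite speed of propagation, $u$ agrees on $\Gamma$ with the solution of the linear equation with data $f$ and source $\one_\Gamma u^5$. Apply \eqref{Str} and a continuity argument.
\end{proof}

The next lemma says that nothing travels at the speed of light. The elliptic argument in its proof also appears in \cite{DKMsmall}.

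\begin{lem}\label{Light}
Let $u_n$ be solutions on $[0,b]$ and let $\omega_n\in\Sp^2$. Assume that $(\partial_t+\omega_n\cdot\nabla)u_n\to0$ in $L^2([0,b]\times B(0,R))$ for every $R$. Then $\vec u_n(t_n)\rightharpoonup0$ for all sequences $t_n\in[0,b]$.
\end{lem}

\begin{proof}
Since $\partial_t^2u_n$ is bounded in $L^\infty_t\dot H^{-1}$, we may assume that $\vec u_n(t)\rightharpoonup\vec U(t)$ uniformly in $t$, with $\vec U$ weakly continuous. By Rellich's theorem $U$ solves \eqref{NLW} in distributions. After extraction and a rotation, $\omega_n\to e_1$. Hence $U=f(x_1-t,x')$ with $f\in\dot H^1(\R^3)$, and $-\Delta_{x'}f=f^5$.

For almost every $x_1$ the function $\varphi=f(x_1,\cdot)$ satisfies $\varphi\in L^6(\R^2)$, $\nabla\varphi\in L^2(\R^2)$ and $-\Delta\varphi=\varphi^5$. It is smooth, and the Pohozaev identity in dimension two reads $\int\varphi^6=0$. So $\vec U=0$.
\end{proof}

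By contradiction and scaling, for each $\eta>0$ there is $R_0=R_0(\eta,A)$ such that, if $u$ is a solution on an interval $I'\ni t$ of length $1/N$ and $\omega\in\Sp^2$, then
\begin{equation}\label{Cost}
|P_Nu(t,x)|>\eta N^{\frac12}\ \Longrightarrow\ N\int_{I'}\int_{B(x,R_0/N)}(\partial_tu+\omega\cdot\nabla u)^2\ge R_0^{-1}.
\end{equation}

\begin{prop}{\textbf{``Flux estimates''}}
For all $z$ and all $\ell,L>0$,
\begin{gather}
\iint_{\Sh_z(\ell,L)\cap\{t>t_z\}}(\partial_tu+\partial_ru)^2\lesssim\ell,\label{Null}\\
\iint_{\Sh_z(\ell,L)}|\nabla_\perp u|^2+r^{-2}u^2\lesssim\ell\log(2+L/\ell).\label{Flux}
\end{gather}
\end{prop}

\begin{proof}
If $\ell\ge L/2$, use \eqref{Bound} and Hardy's inequality. So let $\ell<L/2$. By symmetry we may take $z=0$ and $I\subset[L,2L]$. Write $\Sh:=\Sh_0(\ell,L)$ and
\[
e:=\tfrac12(\partial_tu)^2+\tfrac12|\nabla u|^2-\tfrac16u^6,\qquad\Psi(\sigma):=\int_{-\infty}^\sigma\one_{[-\ell,\ell]}.
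\]
Evaluate $\Psi$ at $r-t$. The local conservation laws of energy and momentum, justified by approximation, give
\begin{align*}
\frac d{dt}\int\Psi e&=-\int\Psi'\Big(\tfrac12(\partial_tu+\partial_ru)^2+\tfrac12|\nabla_\perp u|^2-\tfrac16u^6\Big),\\
\frac d{dt}\int\Psi(e+\partial_tu\,\partial_ru)&=-\int\Psi'(\partial_tu+\partial_ru)^2-\int\frac\Psi r\big(|\nabla_\perp u|^2+2(\partial_tu)^2-2e\big).
\end{align*}
We have $0\le\Psi\le2\ell$, and $r\ge L/2$ on its support. So the second identity gives \eqref{Null}.

To prove \eqref{Flux} we rescale to $\ell=1$ and call $Z$ its left-hand side, which is finite. By \eqref{Ref4}, $\int_{\Sp_r}u^2\lesssim r$. The first identity then gives
\begin{equation}\label{Z}
Z\le C+\frac13\iint_\Sh u^6 .
\end{equation}
Let $\eta>0$. For dyadic $\mu\ge1$, let $E_\mu$ be the set of $t\in I$ such that $|P_Nu(t,x)|>\eta N^{1/2}$ for some $N>1/\mu$ and some $x$ with $||x|-t|\le1$. These sets increase with $\mu$. We claim that
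\begin{equation}\label{Emu}
|E_\mu|\le C_\eta\,\mu .
\end{equation}
We may assume $\mu\le|I|$ and $\mu\le c_\eta L$. For $t\in E_\mu$, apply \eqref{Cost} with $\omega=x/|x|$ and $I'\subset I$. On $B(x,R_0/N)$ the radial direction is $\omega+O(R_0\mu/L)$. Hence the function
\[
s\mapsto\one_I(s)\int_{|r-s|\le(R_0+2)\mu}(\partial_tu+\partial_ru)^2(s,x')\,dx'
\]
has mean at least $(4R_0)^{-1}$ on $I'$. By \eqref{Null} its integral is $O(R_0\mu)$. The Hardy--Littlewood maximal inequality gives \eqref{Emu}.

Now let $t\notin E_\mu$ and $|r-t|\le1$. By Bernstein's inequality $|P_{\le1/\mu}u|\le C\mu^{-1/2}$. So $\varphi:=(|u|-C\mu^{-1/2})_+$ is at most $|P_{>1/\mu}u|$, and \eqref{Ref4} yields $\int_{\Sp_r}\varphi^4\lesssim\eta^2$. Also $u^6\lesssim\mu^{-1}u^4+\varphi^6$. By \eqref{GN}, for almost every such $r$,
\[
\int_{\Sp_r}u^6\lesssim\mu^{-1}+\eta^2\int_{\Sp_r}|\nabla_\perp u|^2+r^{-2}u^2 .
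\]
We use this on $E_{2\mu}\setminus E_\mu$ for $1\le\mu\le L$, and with $\mu\sim L$ for the times outside all these $E_{2\mu}$. On $E_1$ we use $\|u(t)\|_{L^6}\lesssim1$. In view of \eqref{Emu},
\[
\iint_\Sh u^6\le C_\eta\log(2+L)+C\eta^2Z .
\]
Choose $\eta=\eta(A)$ small and insert this in \eqref{Z}.
\end{proof}

We turn to the measure $m$. Let $k$ be the kernel of $P_1$; it is a Schwartz function of mean zero. Put $d_hu:=|u(\cdot+h)-u|+|u(\cdot-h)-u|$. For $E\subset I\times\R^3$ let $E^h$ be the union of $E$ and its spatial translates by $\pm h$. Since $|a^5-b^5|\lesssim(a^4+b^4)|a-b|$, we have
\begin{equation}\label{Diff}
m(E)\lesssim\int_{\R^3}|k(h)|\iint_{E^h}u^4\,d_hu\ dx\,dt\,dh .
\end{equation}

\begin{prop}{\textbf{``Size of the source''}}
For all $z$ and all $\ell,L\ge1$,
\begin{gather}
\sup_t\|F(t)\|_{L^1}\lesssim1,\qquad m(\Sh_z(\ell,L))\lesssim\ell\log(2+L),\label{Mass}\\
\iint_{|t-t_z|\le L}\jb{\sigma_z}^{-2}\,dm\lesssim\log^2(2+L).\label{MassW}
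\end{gather}
\end{prop}

\begin{proof}
We have $\|d_hu\|_{L^2}\lesssim|h|$ and $\|\nabla d_hu\|_{L^2}\lesssim1$. Hence $d_hu$ is $O(|h|^{1/2})$ in $L^3(\R^3)$ and, by \eqref{Trace}, in $L^2(\Sp_r)$. The first fact gives $\int u^4d_hu\,dx\lesssim|h|^{1/2}$, and so $\|F(t)\|_{L^1}\lesssim1$. The second fact, \eqref{GN} and \eqref{Ref4} give
\[
\int_{\Sp_r}u^4\,d_hu\lesssim|h|^{\frac12}\|u\|^4_{L^8(\Sp_r)}\lesssim|h|^{\frac12}\int_{\Sp_r}|\nabla_\perp u|^2+r^{-2}u^2 .
\]
Since $\Sh_z(\ell,L)^h\subset\Sh_z(\ell+|h|,L)$, the bound on shells follows from \eqref{Diff} and \eqref{Flux}. Summing \eqref{Mass} over dyadic $\ell$ and dyadic values of $|t-t_z|$ gives \eqref{MassW}.
\end{proof}

\section{Construction of the nonradiative part}\label{SecCon}

By \eqref{Duh}, $\|D(I)\|_\HH\le2A$ for every compact interval $I$. This wave cannot focus far from $I$.

\begin{lem}
For all $t\in\R$ and all $N$,
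\begin{equation}\label{Single}
\|P_NS(t)D(I)\|_{L^\infty}\lesssim N^{\frac12}\jb{N\dist(t,I)}^{-\frac12}.
\end{equation}
\end{lem}

\begin{proof}
Rescale to $N=1$. If $\dist(t,I)\le1$, use Bernstein's inequality. Otherwise, by Proposition \ref{Disp} and \eqref{MassW}, the times $s\in I$ with $|s-t|\sim L$ contribute $O(L^{-1}\log^2(2+L))$. Sum over dyadic $L\gtrsim\dist(t,I)$.
\end{proof}

In the rest of this section, and in the next two, $u$ is the solution of Theorem \ref{Main}.

\begin{prop}{\textbf{``The two representations of the nonradiative part''}}
The weak limit $u_+$ of $\vec S(-t)\vec u(t)$ as $t\to T_+$ exists. Let $\vec v(t):=\vec u(t)-\vec S(t)u_+$ and $Y(t):=\vec S(-t)\vec v(t)$. Then $\|Y(t)\|_\HH\le2A$, $Y(t)\rightharpoonup0$ as $t\to T_+$, and
\begin{equation}\label{Two}
Y(t)=\vec u(0)-u_++D([0,t]),\qquad -D([t,T])\rightharpoonup Y(t)\ \text{ as }T\to T_+ .
\end{equation}
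Moreover the measures $\EE_t:=\EE[\vec v(t)]$ satisfy
\begin{equation}\label{Ext}
\lim_{R\to\infty}\limsup_{t\to T_+}\EE_t(\{|x|>Rt\})=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $t_n\le t_n'$ tend to $T_+$, and let $D_\infty$ be a weak limit point of $D([t_n,t_n'])$. If $T_+=\infty$, then \eqref{Single} gives $P_NS(t)D_\infty=0$ for all $N$ and $t$. If $T_+<\infty$, then $\|P_ND([t_n,t_n'])\|_\HH\lesssim N(t_n'-t_n)\to0$ by Bernstein's inequality. In both cases $D_\infty=0$. So the weak limit exists, and \eqref{Two} follows from \eqref{Duh}.

By \eqref{Cut}, for large $\rho$ the data $\vec u(0)$ and $u_+$ agree on $|x|>\rho$ with data of arbitrarily small norm. By Lemma \ref{Small}, its proof, and \eqref{Str}, the same is true of $\vec u(t)$ and $\vec S(t)u_+$ on $|x|>\rho+t$. This gives \eqref{Ext}.
\end{proof}

When $T_+<\infty$ we put $Y(t):=0$ for $t\ge T_+$.

\section{Asymptotic frequency localization}\label{SecFreq}

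The following is the main estimate of the paper. We defer its proof to Section \ref{SecKer}.

\begin{prop}{\textbf{``Interaction of the past and the future''}}\label{Inter}
There is $\delta=\delta(A)\in(0,1)$ such that, for all $N$ and all disjoint compact intervals $I_-,I_+\subset[0,T_+)$,
\[
|\jb{P_ND(I_-),P_ND(I_+)}|\lesssim\big(N\dist(I_-,I_+)\big)^{-\delta}.
\]
\end{prop}

\begin{lem}
Let $I_n$ be bounded intervals with $\inf I_n\to T_+$, and let $M\ge1$. Then
\begin{equation}\label{Mean}
\limsup_{n\to\infty}\sum_{N\ge M/|I_n|}\Big\|P_N\frac1{|I_n|}\int_{I_n}Y(t)\,dt\Big\|_\HH^2\lesssim M^{-\delta}.
\end{equation}
\end{lem}

\begin{proof}
Let $t<t'$. Represent $Y(t)$ by the first formula of \eqref{Two} and $Y(t')$ by the second one. Proposition \ref{Inter} gives
\[
|\jb{P_NY(t),P_NY(t')}|\lesssim(N(t'-t))^{-\delta}+|\jb{P_N(\vec u(0)-u_+),P_NY(t')}| .
\]
This is trivial if $t'\ge T_+$. The sum over $N$ of the last term tends to zero as $t'\to T_+$: each term does, and the tails are uniformly small by Cauchy--Schwarz. Now expand the square in \eqref{Mean}, average over $t,t'\in I_n$, and sum over $N$.
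\end{proof}

We apply \eqref{Mean} to test waves that avoid the region where $u$ is large.

\begin{lem}\label{Test}
Let $t_n\to T_+$, and let $\tau_n\ne0$ satisfy $\tau_n/t_n\to0$. Let $I_n$ be the interval with endpoints $0$ and $\tau_n$. Let $\mathcal O_n$ be open and let $f_n,w_n\in\HH$, with $w_n$ bounded. Assume that
\begin{enumerate}[(i)]
\item $f_n=\vec v(t_n)$ on $\mathcal O_n$, and $\eta:=\limsup\|S(s)f_n\|_{X(I_n\times\R^3)}<\eta_0$;
\item $\partial_sS(s)w_n=0$ almost everywhere on $(I_n\times\R^3)\setminus\Gamma(\mathcal O_n)$;
\item $\|P_{\le M/|\tau_n|}w_n\|_\HH\to0$ for every $M$.
\end{enumerate}
Then $\limsup|\jb{\vec v(t_n),w_n}|\le32\,\eta^5\limsup\|w_n\|_\HH$.
\end{lem}

\begin{proof}
Let $\Gamma_n$ be the set of $(s,x)\in\Gamma(\mathcal O_n)$ with $s\in I_n$ and $t_n+s<T_+$. Since $t_n-|\tau_n|\to T_+$, we have $\|S(t_n+s)u_+\|_{X(\Gamma_n)}\to0$. By (i) and Lemma \ref{Small}, $\|u(t_n+\cdot)\|_{X(\Gamma_n)}\le2\eta+o(1)$. For $s\in I_n$, \eqref{Duh} and (ii) give
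\begin{align*}
|\jb{Y(t_n+s),\vec S(-t_n)w_n}-\jb{\vec v(t_n),w_n}|&\le\iint_{\Gamma_n}|u(t_n+s')|^5\,|\partial_{s'}S(s')w_n|\\
&\le(2\eta+o(1))^5\|w_n\|_\HH .
\end{align*}
If $t_n+s\ge T_+$, this is obtained by passing to the weak limit at $T_+$. By \eqref{Mean} and (iii), the mean over $s\in I_n$ of the first scalar product tends to zero.
\end{proof}

We fix an absolute constant $\epsilon_0>0$, small enough for Propositions \ref{Defect} and \ref{Neck}. We identify $f\in\HH$ with $(\nabla f_0,f_1)\in L^2(\R^3;\R^4)$ when we write $|f|^2$ or $\one_Ef$.

\begin{prop}{\textbf{``Asymptotic frequency localization''}}\label{Defect}
Let $t_n\to T_+$, $x_n\in\R^3$ and $0<\lambda_n\le t_n$. Assume that $V_n:=T_{x_n,\lambda_n}^{-1}\vec v(t_n)\rightharpoonup V$, and that $|V_n-V|^2dx$ converges vaguely to $\nu$. Then $\nu$ is a finite sum of atoms, each of mass larger than $\epsilon_0$.
\end{prop}

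\begin{proof}
Let $B$ be a closed ball with $\nu(4B)\le2\epsilon_0$. Take cutoffs $\chi,\tilde\chi$ with values in $[0,1]$, equal to $1$ on $B$ and $3B$, and supported in $2B$ and $4B$, respectively. In the rescaled variables put
\[
w_n:=\chi(V_n-V),\qquad f_n:=V+\tilde\chi(V_n-V).
\]
The sequence $w_n$ is weakly null and supported in a fixed ball, so $P_{\le M}w_n\to0$ for every $M$. Hence (iii) holds if $\tau_n\to0^+$ slowly enough. Condition (ii) holds for large $n$, with $\mathcal O_n$ the interior of $3B$. In the original variables the time is $\lambda_n\tau_n=o(t_n)$.

By Rellich's theorem, derivatives falling on the cutoffs are negligible. Also $\|S(s)V\|_{X([0,\tau_n]\times\R^3)}\to0$. Thus $\eta$ and $\limsup\|w_n\|_\HH$ are at most $C\nu(4B)^{1/2}$, while $\jb{V_n,w_n}\to\int\chi\,d\nu$. Lemma \ref{Test} gives
\[
\nu(B)\le C\nu(4B)^3
\]
with $C$ absolute. Shrinking $B$ to a point, we see that $\nu$ has no atom of mass at most $\epsilon_0$. Next, cover a compact set containing no atom by balls $B$ of a small common radius, centered in it, such that the $4B$ have bounded overlap. Its measure is $\lesssim\sup_B\nu(4B)^2$, which tends to zero with the radius.
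\end{proof}

\section{Asymptotic spatial localization}\label{SecSpat}

\subsection{Asymptotic partial spatial localization}
We first show that a long annulus with small energy has, in the limit, no energy away from its ends.

\begin{prop}{\textbf{``No energy in long annuli''}}\label{Neck}
Let $t_n\to T_+$, $x_n\in\R^3$, $0<a_n<b_n\le t_n$ and $R_n\to\infty$. If $\EE_{t_n}(\{a_n\le|x-x_n|\le b_n\})\le\epsilon_0$, then
\[
\EE_{t_n}(\{R_na_n\le|x-x_n|\le b_n/R_n\})\to0 .
\]
\end{prop}

\begin{proof}
We use coordinates centered at $x_n$, and we may assume $R_na_n<b_n/R_n$. We often drop the index $n$. Let $M:=\log R_n$. By the pigeonhole principle there are $a$ and $b$ with
\[
[a,M^3a]\subset[a_n,R_na_n],\qquad[b,M^3b]\subset[b_n/R_n,b_n],
\]
such that the two annuli with these ranges of radii have $\EE_{t_n}$-measure $o(1)$.

We define $f$ and $w$ by multiplying $\vec v(t_n)$ by standard radial cutoffs. For $f$, the cutoff equals $1$ on $\mathcal O:=\{2a<|x|<M^3b/2\}$ and is supported in $\{a\le|x|\le M^3b\}$. For $w$, it equals $1$ on $\{M^3a\le|x|\le b\}$ and is supported in $\{M^3a/2\le|x|\le2b\}$. Along a subsequence $\|w\|_\HH\to\kappa$, and \eqref{Cut} gives
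\[
\kappa^2\le\epsilon_0,\qquad\|f-w\|_\HH\to0,\qquad\jb{\vec v(t_n),w}\to\kappa^2 .
\]
It suffices to prove that $\kappa=0$. For any choice of $\tau$, condition (i) of Lemma \ref{Test} holds with $\eta\le C\kappa$. The constants $C$ in this proof are absolute.

Let $w^l$ be the convolution of $w$ with a standard mollifier supported in $B(0,Ma)$, and let $w^h:=w-w^l$.

\underline{High frequencies}. We apply Lemma \ref{Test} to $w^h$ with $\tau:=M^2a$. Its support lies in $\{M^3a/4\le|x|\le3b\}$, so (ii) holds. The multiplier that takes $w$ to $w^h$ is $O(Ma|\xi|)$, so (iii) holds. Hence $|\jb{\vec v(t_n),w^h}|\le C\kappa^6+o(1)$.

\underline{Low frequencies}. Write $w^l=w^++w^-+w^0$ by restricting $\RR w^l$ to $\sigma>2a$, to $\sigma<-2a$ and to $|\sigma|\le2a$. By Proposition \ref{Rep},
\[
\|\partial_\sigma\RR w^l\|_{L^2}=\|\partial_t\vec S(t)w^l\|_\HH\lesssim(Ma)^{-1}.
\]
The one-dimensional Sobolev inequality in $\sigma$ gives
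\[
\|w^0\|_\HH^2\lesssim a\,\|\RR w^l\|_{L^2}\|\partial_\sigma\RR w^l\|_{L^2}\lesssim M^{-1}.
\]
Let $\zeta$ be a fixed cutoff, dilated so that it equals $1$ on $B(0,Mb)$ and is supported in $B(0,2Mb)$. Multiplication by $\zeta$ is bounded on $\HH$, with an absolute bound. Therefore
\[
w^l=\zeta w^l=\zeta w^++\zeta w^-+o_\HH(1).
\]
We apply Lemma \ref{Test} to $\zeta w^\pm$ with $\tau:=\pm Mb/4$, which is $o(t_n)$. For $s$ between $0$ and $\tau$, the wave $\vec S(s)(\zeta w^\pm)$ agrees with $\vec S(s)w^\pm$ on $|x|<3Mb/4$. By Proposition \ref{Rep} it is supported in $\{2a+|s|\le|x|\le3Mb\}$, and (ii) follows. After a dilation that turns $Mb$ into $1$, the function $\RR w^\pm$ is supported in $|\sigma|\le3/M$. So the dilated $\zeta w^\pm$ is weakly null and supported in a fixed ball, and (iii) follows. Hence $|\jb{\vec v(t_n),w^l}|\le C\kappa^6+o(1)$.

Altogether $\kappa^2\le C\kappa^6\le C\epsilon_0^2\kappa^2$, so that $\kappa=0$.
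\end{proof}

\subsection{Final asymptotic spatial localization}

Fix $t>0$. Call a ball \emph{heavy} if its $\EE_t$-measure is at least $\epsilon_0$. We select disjoint heavy balls $B_1,B_2,\dots$ successively. At each step, the radius is at most twice the infimum of the radii of the heavy balls that are disjoint from those already selected. The process stops after $O(1)$ steps. Every heavy ball $B$ meets some $B_j$ whose radius is at most twice that of $B$.

The \emph{centers} are the origin and the centers of the $B_j$. To each center $c$ we attach the following \emph{radii}: the number $t$, and for each integer $k\ge1$ the smallest $r$ with $\EE_t(B(c,r))=k\epsilon_0$, provided that it exists and is less than $t$. A \emph{node} $\alpha=(x_\alpha,\lambda_\alpha)$ is a center together with one of its radii. There are at most $J=J(A)$ nodes. We put $T_\alpha:=T_{x_\alpha,\lambda_\alpha}$ and, for $R\ge1$,
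\[
\Omega_\alpha(R):=\overline B(x_\alpha,R\lambda_\alpha)\setminus\bigcup_{\beta:\ \lambda_\beta<\lambda_\alpha}B(x_\beta,\lambda_\alpha/R).
\]

\begin{prop}{\textbf{``Final asymptotic spatial localization''}}\label{Final}
We have
\[
\lim_{R\to\infty}\limsup_{t\to T_+}\EE_t\Big(\R^3\setminus\bigcup_\alpha\Omega_\alpha(R)\Big)=0 .
\]
\end{prop}

\begin{proof}
By \eqref{Ext} we need only consider points $x$ outside the union with $|x|\le Rt$. Choose a node $\alpha$ with $|x-x_\alpha|\le R\lambda_\alpha$ and $\lambda_\alpha$ minimal; the node $(0,t)$ is a competitor. Since $x\notin\Omega_\alpha(R)$, there is a node $\beta$ with $\lambda_\beta<\lambda_\alpha$ and $|x-x_\beta|<\lambda_\alpha/R$.

Let $a<\lambda_\alpha\le b$ be consecutive radii attached to $x_\beta$. They exist because $\lambda_\beta<\lambda_\alpha\le t$. By the minimality of $\lambda_\alpha$,
\[
Ra<|x-x_\beta|<b/R .
\]
The annulus between two consecutive radii has measure at most $\epsilon_0$, and there are at most $J$ such annuli. The claim follows from Proposition \ref{Neck}, applied along arbitrary sequences $t_n\to T_+$ and $R_n\to\infty$.
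\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $p_\alpha(x):=\lambda_\alpha/(\lambda_\alpha^2+|x-x_\alpha|^2)$, and let $E_\alpha$ be the set where $p_\alpha>p_\beta$ for all other nodes $\beta$. These sets partition $\R^3$ up to a null set. The action of $G$ extends unitarily to $L^2(\R^3;\R^4)$, and it commutes with the orthogonal projection $\Pi$ onto $\HH$. Therefore
\begin{equation}\label{Sum}
\vec v(t)=\sum_\alpha T_\alpha\Pi H_\alpha(t),\qquad H_\alpha(t):=T_\alpha^{-1}\big(\one_{E_\alpha}\vec v(t)\big).
\end{equation}
We claim that, for any $t_n\to T_+$ and any choice of a node $\alpha$ at each time $t_n$, the sequence $H_\alpha(t_n)$ has a convergent subsequence. After extraction, the number of nodes is constant and we can label them independently of $n$. We may also assume that, for each label $\beta$, the sequence $T_\beta^{-1}\vec v(t_n)$ has a weak limit $V_\beta$ and a measure $\nu_\beta$ as in Proposition \ref{Defect}. Fix $R\ge1$.

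\underline{Result 1}: We have $\one_{\Omega_\beta(R)}(\vec v(t_n)-T_\beta V_\beta)\to0$ in $L^2$.

Let $q$ be an atom of $\nu_\beta$. Its mass exceeds $\epsilon_0$, so there are heavy balls of radius $o(\lambda_\beta)$ centered at $x_\beta+\lambda_\beta q$. They meet selected balls of radius $o(\lambda_\beta)$. Hence there are nodes $\gamma$ with $\lambda_\gamma+|x_\gamma-x_\beta-\lambda_\beta q|=o(\lambda_\beta)$. It follows that, for large $n$, the rescaled sets $\Omega_\beta(R)$ lie in a fixed compact set containing no atom of $\nu_\beta$. This set is $\nu_\beta$-null by Proposition \ref{Defect}, which proves Result 1.

\underline{Result 2}: If $E_\alpha$ meets $\Omega_\beta(R)$, then $T_\alpha^{-1}T_\beta$ lies in a compact subset of $G$ depending only on $R$.

At a common point $x$ we have $p_\alpha\ge p_\beta\ge(2R^2\lambda_\beta)^{-1}$. Since $p_\alpha\le\lambda_\alpha^{-1}$ and $p_\alpha\le(2|x-x_\alpha|)^{-1}$, we get $\lambda_\alpha\le2R^2\lambda_\beta$ and $|x_\alpha-x_\beta|\le2R^2\lambda_\beta$. If $\lambda_\alpha<\lambda_\beta$, then $|x-x_\alpha|\ge\lambda_\beta/R$, whence $\lambda_\alpha\ge\lambda_\beta/(2R^4)$. This proves Result 2.

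Remove overlaps to obtain disjoint sets $\Omega'_\beta\subset\Omega_\beta(R)$ with the same union. By Result 1 and Proposition \ref{Final},
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\Big\|H_\alpha(t_n)-\sum_\beta T_\alpha^{-1}\big(\one_{E_\alpha\cap\Omega'_\beta}T_\beta V_\beta\big)\Big\|_{L^2}=0 .
\]
Each term of the sum has the form $T_\alpha^{-1}T_\beta(\one_EV_\beta)$, where $E$ is a Boolean combination of boundedly many balls and half-spaces. Any sequence of such indicator functions has a subsequence converging almost everywhere. By Result 2, for fixed $R$ the sum stays in a compact subset of $L^2$. Thus $\{H_\alpha(t_n)\}$ is totally bounded, and the claim holds.

Let $K$ consist of $0$ and of all limits of sequences $\Pi H_\alpha(t_n)$ with $t_n\to T_+$. By the claim and a diagonal argument, $K$ is compact and $\max_\alpha\dist_\HH(\Pi H_\alpha(t),K)\to0$. The theorem follows from \eqref{Sum}.
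\end{proof}

\section{Perturbation argument}\label{SecPert}

It remains to prove Proposition \ref{Inter}. In this section we show that a large local Strichartz norm has only two possible causes: either every null derivative of $u$ is large nearby, or the free evolution of the initial data is.

\begin{prop}{\textbf{``Perturbation argument''}}\label{Pert}
There is $R_1=R_1(A)\ge10$ with the following property. Let $u$ be a solution on $[t_0,b]$, where $t_0\le-1$ and $0<b\le1$. Let $u^{\mathrm{lin}}(t):=S(t-t_0)\vec u(t_0)$. If, for some $\omega\in\Sp^2$,
\[
\int_{-1}^0\int_{|x|\le R_1}(\partial_tu+\omega\cdot\nabla u)^2\le R_1^{-1}\qquad\text{and}\qquad\|u^{\mathrm{lin}}\|_{L^8(\{|y|\le R_1\})}\le R_1^{-1},
\]
then $\|u\|_{L^8([0,b]\times B(0,3))}\le1$.
\end{prop}

\begin{proof}
Suppose that $u_n$, $\omega_n$ are counterexamples with $R_1=n$. The maximal inequality provides $s_n\in[-1,-1/2]$ such that
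\begin{equation}\label{Max}
\sup_{0<\lambda\le1/2}\frac1\lambda\int_{s_n}^{s_n+\lambda}\int_{|x|\le n}(\partial_tu_n+\omega_n\cdot\nabla u_n)^2\lesssim\frac1n .
\end{equation}
Let $\varphi_n(t):=S(t-s_n)\vec u_n(s_n)$ and $E_n:=[s_n,1]\times B(0,5)$. It is enough to show that $\|\varphi_n\|_{L^8(E_n)}\to0$. Indeed, interpolation with the $L^4_tL^{12}_x$ bound then gives $\|\varphi_n\|_{X(E_n)}\to0$, and Lemma \ref{Small} yields a contradiction.

Assume that $\|\varphi_n\|_{L^8(E_n)}$ is bounded below along a subsequence. Since $|P_{\le N_0}\varphi_n|\lesssim N_0^{1/2}$, the same holds for $P_{>N_0}\varphi_n$ with a fixed small $N_0$. By \eqref{Ref8} there are $c>0$, $N_n>N_0$ and $(t_n,x_n)\in E_n$ with
\begin{equation}\label{Bub}
|P_{N_n}\varphi_n(t_n,x_n)|\ge cN_n^{1/2}.
\end{equation}
After extraction there are two cases.

\underline{$N_n(t_n-s_n)$ is bounded}. Consider the solutions
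\[
N_n^{-1/2}u_n(s_n+t/N_n,\,x_n+x/N_n),\qquad 0\le t\le N_0/2 .
\]
By \eqref{Max} they satisfy the hypothesis of Lemma \ref{Light}. Their data at time $0$ are therefore weakly null, which contradicts \eqref{Bub}.

\underline{$N_n(t_n-s_n)\to\infty$}. We have $\varphi_n(t)-u_n^{\mathrm{lin}}(t)=S(t)D([t_0,s_n])$, with $t_0$ and $D$ those of $u_n$. By \eqref{Single}, the bound \eqref{Bub} holds for $u_n^{\mathrm{lin}}$ with constant $c/2$. But the free waves $N_n^{-1/2}u_n^{\mathrm{lin}}(t_n+t/N_n,x_n+x/N_n)$ have bounded energy and tend to zero in $L^8_{\mathrm{loc}}$. Their data are weakly null, and we again reach a contradiction.
\end{proof}

\section{Kernel estimate}\label{SecKer}

We now prove Proposition \ref{Inter}.

\subsection{Preliminaries}
By scaling we take $N=1$. Let $I_-=[a,t]$ and $I_+=[t',b]$, and put $\tau:=t'-t$. Since $\|D(I_\pm)\|_\HH\le2A$, we may assume that $\tau$ is positive and large. Let
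\[
I_-^k:=I_-\cap[t-2^k\tau,t],\qquad I_+^k:=I_+\cap[t',t'+2^k\tau].
\]
For $k\ge1$ the set $(I_-^k\times I_+^k)\setminus(I_-^{k-1}\times I_+^{k-1})$ is a union of at most two rectangles. On them $L\le s'-s\le6L$ with $L=2^{k-1}\tau$, and the same holds on $I_-^0\times I_+^0$ with $L=\tau$. So it suffices to prove that
\begin{equation}\label{Goal}
|\jb{P_1D(I_-),P_1D(I_+)}|\lesssim L^{-\delta}
\end{equation}
when $L$ is large and $L\le s'-s\le6L$ for all $(s,s')\in I_-\times I_+$.

Let $I$ be the convex hull of $I_-\cup I_+$, and let $m_\pm$ be the restriction of $m$ to $I_\pm\times\R^3$. By \eqref{Mass} these measures have total mass $O(L)$. We have
\begin{equation}\label{Pair}
\jb{P_1D(I_-),P_1D(I_+)}=\int_{I_-\times\R^3}F(z)\phi(z)\,dz,\qquad\phi(z):=\int_{I_+\times\R^3}\KK(y-z)F(y)\,dy .
\end{equation}
We put $\mu:=L^\gamma$, where $\gamma=\gamma(A)\in(0,1/100)$ is fixed below.

\subsection{Good and bad cubes}
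Tile spacetime by cubes $Q=[t_Q,t_Q+\mu)\times(x_Q+[0,\mu)^3)$, and keep those that meet $I_+\times\R^3$ in positive measure. Let
\[
Q^*:=([t_Q,t_Q+\mu]\cap I)\times B(x_Q,3\mu).
\]
We call $Q$ \emph{good} if $\|u\|_{L^8(Q^*)}\le1$, and \emph{bad} otherwise. Let $\mathcal G$ be the part of $I_+\times\R^3$ covered by the good cubes.

\begin{lem}\label{Cubes}
We have $m(\mathcal G)\lesssim L\mu^{-1/2}$. Moreover there is an integer $J_0=J_0(A)$, independent of $\gamma$, such that for each $z\in I_-\times\R^3$ at most $J_0$ bad cubes meet $\{y\in I_+\times\R^3:|\sigma_z(y)|\le\mu\}$.
\end{lem}

\begin{proof}
Let $e_Q:=\EE[\vec u(t_Q)](B(x_Q,10\mu))$. Then $\sum_Qe_Q\lesssim L/\mu$. If $e_Q$ is below a small absolute constant, \eqref{Cut} and Lemma \ref{Small} give $\|u\|^8_{L^8(Q^*)}\lesssim e_Q^{4/3}\le e_Q$. So $\|u\|^8_{L^8(Q^*)}\lesssim e_Q$ for every good cube. For $|h|\le\mu$ the set $\mathcal G^h$ is covered by the $Q^*$ with $Q$ good. Hence
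\[
\iint_{\mathcal G^h}u^4d_hu\le\|u\|^4_{L^8(\mathcal G^h)}\|d_hu\|_{L^2(I\times\R^3)}\lesssim(L/\mu)^{\frac12}L^{\frac12}|h| .
\]
The values $|h|>\mu$ contribute $O(L/\mu)$ to \eqref{Diff}. This proves the first claim.

Let $Q$ be a bad cube meeting the set in the statement. Apply Proposition \ref{Pert} at scale $\mu$ around $(t_Q,x_Q)$, with $t_0=\inf I$ and $\omega=(x_Q-x_z)/|x_Q-x_z|$. On $B(x_Q,R_1\mu)$ the radial direction from $x_z$ is $\omega+O(\mu/L)$. So, for large $L$, at least one of the quantities
\[
\frac1\mu\int_{t_Q-\mu}^{t_Q}\int_{B(x_Q,R_1\mu)}(\partial_tu+\partial_ru)^2,\qquad\int_{|y-(t_Q,x_Q)|\le R_1\mu}|u^{\mathrm{lin}}|^8\,dy
\]
is $\gtrsim1$. As $Q$ varies, the domains of integration have bounded overlap. Those of the first kind lie in $O(1)$ shells of width $O(\mu)$ with vertex $z$. By \eqref{Null} and \eqref{Str}, both quantities have bounded sums over $Q$.
\end{proof}

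We now fix $\gamma$ by requiring that $\mu^{2\cdot13^{J_0^2+1}}=L^{1/100}=:\rho_*$.

\subsection{The modified fundamental solution}
For $\omega_0\in\Sp^2$ and $0<\theta\le1/100$, let $\beta\ge0$ be a smooth function on $\Sp^2$, supported within angle $\theta$ of $\omega_0$, with $\int\beta=1$ and $|\nabla^k\beta|\lesssim_k\theta^{-2-k}$. With $g$ as in \eqref{Kernel}, set
\[
\Phi_{\omega_0,\theta}(t,x):=\int_{\Sp^2}g(\omega\cdot x-t)\,\beta(\omega)\,d\omega .
\]
This is a free wave with Schwartz data. In Section \ref{SecMod} we prove that $\Phi=\Phi_{\omega_0,\theta}$ satisfies, uniformly in $\theta$ and with $\sigma:=\omega_0\cdot x-t$,
\begin{gather}
|\Phi(y)-g(\sigma)|\lesssim\theta|x|,\label{P1}\\
|\Phi(y)|+|\partial_t\Phi(y)|\lesssim\jb\sigma^{-3}+\jb\sigma^{-1}\jb{|x|-|t|}^{-3},\label{P2}\\
|\Phi(y)|+|\partial_t\Phi(y)|\lesssim|y|^{-\frac12}\jb{|x|-|t|}^{-3}\qquad\text{if }|y|\ge\theta^{-4}.\label{P3}
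\end{gather}

Fix $z\in I_-\times\R^3$. Each bad cube counted in Lemma \ref{Cubes} lies within distance $3\mu$ of a point of $(I_+\times\R^3)\cap\{\sigma_z=0\}$; choose one such point per cube. There are fewer than $J_0^2$ distances between these points. So there is $R=\mu^{2\cdot13^k}$, with $0\le k\le J_0^2$, such that none of the distances lies in $[R/2,R^{13}/2)$. Let $\{y_i=(t_i,x_i)\}$ be a maximal subset of the points with mutual distances at least $R/2$. Put
\[
\theta:=R^{-3},\qquad\rho:=\theta^{-4}=R^{12}\le\rho_* .
\]
Let $\mathcal B_i\subset\mathcal B_i'$ be the closed spacetime balls with center $y_i$ and radii $R$ and $\rho$. The $\mathcal B_i'$ are pairwise disjoint, and the $\mathcal B_i$ cover the bad cubes in question. Thus, up to a null set,
\begin{equation}\label{Cover}
\{y\in I_+\times\R^3:|\sigma_z(y)|\le\mu\}\setminus\bigcup_i\mathcal B_i\subset\mathcal G .
\end{equation}
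Let $r_i:=|x_i-x_z|\sim L$ and $\omega_i:=(x_i-x_z)/r_i$. We define
\[
\Phi_i(y):=r_i^{-1}\Phi_{\omega_i,\theta}(y-y_i),\qquad\tilde\KK_z(y):=\KK(y-z)-\sum_i\Phi_i(y),
\]
so that
\begin{equation}\label{Split}
|\phi(z)|\le\int|\tilde\KK_z|\,dm_++\sum_i\Big|\int_{I_+\times\R^3}\Phi_iF\Big| .
\end{equation}
The bounds obtained below for these two terms do not involve the choices just made, so their measurability in $z$ is irrelevant.

\subsection{Estimate of $\tilde\KK_z$}
On $\mathcal B_i'$, Taylor's formula gives
\begin{equation}\label{Taylor}
\sigma_z(y)=\omega_i\cdot(x-x_i)-(t-t_i)+O(\rho_*^2/L).
\end{equation}
Let $\mathcal C:=(\bigcup_i\mathcal B_i)^c$. Since the $\mathcal B'_i$ are disjoint,
\[
|\tilde\KK_z|\le\sum_i\one_{\mathcal B_i}|\KK(\cdot-z)-\Phi_i|+\sum_i\one_{(\mathcal B_i')^c}|\Phi_i|+\one_{\mathcal C}\Big(|\KK(\cdot-z)|+\sum_i\one_{\mathcal B_i'}|\Phi_i|\Big).
\]
We multiply by $L$ and integrate the three terms against $m_+$.
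\begin{itemize}
\item By \eqref{Kernel}, \eqref{P1} and \eqref{Taylor}, on $\mathcal B_i$ we have
\[
L|\KK(\cdot-z)-\Phi_i|\lesssim\theta R+\rho_*^2/L\lesssim R^{-2}.
\]
Also $m(\mathcal B_i)\lesssim R$ by \eqref{Mass}. The first term contributes $O(R^{-1})$.
\item By \eqref{P3}, and \eqref{MassW} with vertex $y_i$, the second term contributes $O(\rho^{-1/2}\log^2L)$.
\item By Proposition \ref{Disp}, \eqref{P2} and \eqref{Taylor}, $L$ times the third term is
\[
\lesssim\one_{\mathcal C}\Big(\jb{\sigma_z}^{-3}+\jb{\sigma_z}^{-1}\sum_i\jb{\sigma_{y_i}}^{-3}\Big).
\]
By \eqref{MassW}, the region $|\sigma_z|>\mu$ contributes $O(\mu^{-1}\log^2L)$. In the region $|\sigma_z|\le\mu$ this expression is $O(\one_{\mathcal G}\jb{\sigma_z}^{-1})$, by \eqref{Cover}.
\end{itemize}
Therefore
\begin{equation}\label{Err}
L\int|\tilde\KK_z|\,dm_+\lesssim\mu^{-1}\log^2L+\int_{\mathcal G\cap\{|\sigma_z|\le\mu\}}\frac{dm(y)}{\jb{\sigma_z(y)}}=:Z_1(z).
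\end{equation}
Recall that $\sigma_z(y)=\sigma_y(z)$. For $y\in\mathcal G$, a dyadic summation of \eqref{Mass} gives $\int_{|\sigma_y|\le\mu}\jb{\sigma_y}^{-1}dm_-\lesssim\log^2L$. By Fubini's theorem and Lemma \ref{Cubes},
\begin{equation}\label{Z1}
\frac1L\int Z_1\,dm_-\lesssim\mu^{-\frac12}\log^2L .
\end{equation}

\subsection{Estimate of the wave packets}
Consider the free wave
\[
w(t):=P_1S(t)D(I_+)=\int_{I_+}\frac{\sin((t-s)|\nabla|)}{|\nabla|}F(s)\,ds,
\]
and let $W:=|w|+|\partial_tw|$. Here we use that $\|D(I_+)\|_\HH\le2A$. Together with \eqref{Str4} it gives
\[
\|W\|_{L^\infty_tL^2_x}+\|W\|_{L^4_{t,x}}\lesssim1 .
\]
The symplectic pairing of two free waves is constant in time. Applying this to $\Phi_i$ and to each wave $|\nabla|^{-1}\sin((t-s)|\nabla|)F(s)$, we get, for every $t$,
\[
\int_{I_+\times\R^3}\Phi_iF=\int_{\R^3}(\Phi_i\,\partial_tw-\partial_t\Phi_i\,w)(t,x)\,dx .
\]
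We average over $t\in[t_i,t_i+1]$. Inside $\mathcal B_i'$ we use \eqref{P2} and H\"older's inequality. Outside $\mathcal B_i'$, \eqref{P3} shows that $L(|\Phi_i|+|\partial_t\Phi_i|)$ is $O(\rho^{-2})$ in $L^2_x$. Hence
\begin{equation}\label{Pack}
L\sum_i\Big|\int_{I_+\times\R^3}\Phi_iF\Big|\lesssim\mu^{-1}+\rho_*^3\|W\|_{L^4(\Sigma_z)}=:Z_2(z),
\end{equation}
where the set $\Sigma_z:=\{y:|\sigma_z(y)|\le2\rho_*,\ L/2\le t-t_z\le7L\}$ contains all the $\mathcal B_i'$. By \eqref{Mass}, $m_-(\{z:y\in\Sigma_z\})\lesssim\rho_*\log L$ for every $y$. So $\int\|W\|_{L^4(\Sigma_z)}^4dm_-(z)\lesssim\rho_*\log L$, and H\"older's inequality yields
\begin{equation}\label{Z2}
\frac1L\int Z_2\,dm_-\lesssim\mu^{-1}+L^{-\frac14}\rho_*^3(\rho_*\log L)^{\frac14}\lesssim\mu^{-1}+L^{-\frac15}.
\end{equation}

\subsection{Conclusion}
By \eqref{Split}, \eqref{Err} and \eqref{Pack}, $|\phi|\lesssim(Z_1+Z_2)/L$ on $I_-\times\R^3$. Inserting this in \eqref{Pair} and using \eqref{Z1} and \eqref{Z2}, we obtain \eqref{Goal} with $\delta:=\gamma/4$. This proves Proposition \ref{Inter}, given \eqref{P1}--\eqref{P3}.

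\section{Modified fundamental solution: estimates of the wave packets}\label{SecMod}

We finish by proving \eqref{P1}--\eqref{P3}. The first bound is the mean value theorem. For the other two we use only that $\hat g\in C_c^\infty(\R\setminus\{0\})$, so that $g$ has Schwartz primitives $g_k$ of every order $k$. This property is shared by $g'$ and $g(-\,\cdot)$. It is therefore enough to estimate $\Phi$ itself, at points where the angle $\alpha$ between $x\neq0$ and $\omega_0$ is at most $\pi/2$.

Let $r:=|x|$. In spherical coordinates with axis $x$,
\[
\Phi(t,x)=\int_{-1}^1b(c)\,g(rc-t)\,dc,
\]
where $b(c)$ is the integral of $\beta$, with respect to the longitude, over the circle $\omega\cdot x=rc$. Put $\kappa:=\theta(\theta+\alpha)$. The function $b$ vanishes near $c=-1$, and
\begin{equation}\label{bc}
\supp b\subset\{|c-\cos\alpha|\lesssim\kappa\},\qquad|b^{(k)}|\lesssim_k\kappa^{-1-k}\ \text{ on }[-1,1].
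\end{equation}
Indeed, if $\alpha\ge2\theta$, the relevant longitudes form an interval of length $O(\theta/\alpha)$, and each derivative in $c$ costs $O((\alpha\theta)^{-1})$. If $\alpha<2\theta$, then $\theta^2b$ is an even function of $\sqrt{1-c^2}/\theta$ with bounded derivatives of all orders. Hence it is a function of $(1-c^2)/\theta^2$ with the same property.

Let $\Lambda:=r\kappa$. On the support of $b$ we have $rc-t=\sigma+O(\Lambda)$. So, for a suitable constant $C$,
\begin{equation}\label{Easy}
|\Phi(y)|\lesssim\jb\sigma^{-3}\qquad\text{if }\Lambda\le1\text{ or }|\sigma|\ge C\Lambda .
\end{equation}
On the other hand, seven integrations by parts give
\[
\Phi(y)=\sum_{k=0}^6\frac{(-1)^kb^{(k)}(1)}{r^{k+1}}\,g_{k+1}(r-t)-\frac1{r^7}\int_{-1}^1b^{(7)}(c)\,g_7(rc-t)\,dc .
\]
By \eqref{bc}, and since $|r-t|\ge|r-|t||$, we deduce that
\begin{equation}\label{Hard}
|\Phi(y)|\lesssim\Lambda^{-1}\jb{r-|t|}^{-3}+\Lambda^{-7}\qquad\text{if }\Lambda\ge1 .
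\end{equation}
When \eqref{Easy} does not apply we have $\Lambda\gtrsim\jb\sigma$, so \eqref{P2} follows from \eqref{Easy} and \eqref{Hard}.

Finally let $|y|\ge\theta^{-4}$. If $|t|\ge2r$, then $|\Phi(y)|\lesssim|y|^{-7/2}$ by the decay of $g$. If $|t|<2r$, then $\Lambda\ge\theta^2r\ge|y|^{1/2}/3\ge1$, and \eqref{Hard} gives
\[
|\Phi(y)|\lesssim|y|^{-\frac12}\jb{r-|t|}^{-3}+|y|^{-\frac72}.
\]
Since $\jb{r-|t|}\lesssim|y|$, we obtain \eqref{P3} in both cases.

\end{document}
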